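# The critical zeros of the Selberg zeta-function for Γ₀(4), and generic absence of cusp forms for unitary characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruggeman, Fraczek and Mayer constructed curves $\frac12+i\tau_k(\alpha)$ of zeros of the Selberg zeta-function of $\Gamma_0(4)$ with Selberg's character $\chi_\alpha$. We prove that, for all but countably many $\alpha$, these are all the zeros on the upper half of the critical line. Weyl's law for cusp forms then fails by a factor of two. We also prove that on every finite-area hyperbolic surface with at least four cusps, a generic character with continuous spectrum has no cusp forms at all. No hypothesis on spectral multiplicities is used.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and $\Delta=-y^2(\partial_x^2+\partial_y^2)$. The group $\Gamma_0(4)\subset\mathrm{PSL}_2(\mathbb R)$ is free on $\pi_\infty:z\mapsto z+1$ and $\pi_0:z\mapsto z/(1-4z)$. Selberg's characters [Se] are given by $\chi_\alpha(\pi_\infty)=e(\alpha)$ and $\chi_\alpha(\pi_0)=1$. Let $Z(\alpha,s)$ be the associated Selberg zeta-function.

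For any cofinite group and unitary character, the order of the Selberg zeta-function at $\frac12+it$, $t>0$, is the dimension of the space of cusp forms with eigenvalue $\frac14+t^2$ [He, Ch. X, Thm. 5.3]. The reflection $\iota z=\bar z/(2\bar z-1)$ preserves $\chi_\alpha$ and splits the cusp forms into even and odd ones.

### Previous results

Put $L=\log(4/(\pi^2\alpha))$. Let $\varphi$ be the continuous function with $\varphi(0)=0$ and
$$e^{i\varphi(t)}=\pi^{2it}\,\frac{2^{1+2it}-1}{2^{1-2it}-1}\,\frac{\zeta(-2it)}{\zeta(2it)} .$$
Bruggeman, Fraczek and Mayer [BFM, Thm. 1.1] construct, for each $k\ge1$ and small $\alpha>0$, a real-analytic curve of zeros $\frac12+i\tau_k(\alpha)$ with
$$\tau_k(\alpha)=\pi k/L+O(k^2/L^3).\tag{1}$$
On a compact interval $I\subset(0,\infty)$ free of unperturbed zeros, their Theorem 1.2 inverts $t=\tau_k(\alpha)$ for large $k$:
$$\pi\alpha=e^{(\varphi(t)+\pi k_I-2\pi k)/2t}\bigl(1+O(e^{-\pi k/t})\bigr),\tag{2}$$
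with an undetermined integer $k_I$. They leave open whether there are other families of zeros on the critical line. The computations in [BFM] and [FM] suggest that every odd family tends to $\frac12$ as $\alpha\downarrow0$, and that even cusp forms occur only at isolated points.

The last statement is an instance of the Phillips–Sarnak conjecture [PS1] that cusp forms generically disappear. Criteria for dissolving cusp forms are given in [PS1, BV, PR]. The results on generic disappearance or failure of Weyl's law, in [PS2] for these characters and in [Wo, Lu] for deformations of the group, assume bounds on multiplicities; see the introduction of [HJ]. Hillairet and Judge [HJ] proved generic absence of embedded eigenvalues unconditionally for Neumann triangles with one cusp. Their generic triangles do not come from discrete groups.

### New results

Let $N(t)$ count, with multiplicity, the odd cuspidal eigenvalues $\le\frac14+t^2$ for $\alpha=0$.

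**Theorem 1.** *The curves (1) extend to real-analytic functions $\tau_k:(0,1)\to(0,\infty)$ with the following properties.*

**(a)** *For every $\alpha\in(0,1)$, the eigenvalues of odd cusp forms, with multiplicity, are exactly the numbers $\frac14+\tau_k(\alpha)^2$, $k\geq 1$. Each $\tau_k$ tends to $0$ at both ends of $(0,1)$.*

**(b)** *The set of $(\alpha,\lambda)$ for which there is a nonzero even cusp form has no accumulation point in $(0,1)\times\mathbb R$.*

**(c)** *For all but countably many $\alpha\in(0,1)$, the zeros of $Z(\alpha,\cdot)$ on $\frac12+i(0,\infty)$ are exactly the points $\frac12+i\tau_k(\alpha)$, and they are simple. Their number up to height $T$ is asymptotic to $T^2/4$, whereas Weyl's law would give $T^2/2$.*

**(d)** *Let $I\subset[0,\infty)$ be a compact interval containing no jump of $N$. For small $\alpha$ and all $k$ with $t=\tau_k(\alpha)\in I$,*
$$2t\log\frac1{\pi\alpha}+\varphi(t)+2\pi N(t)=2\pi k+O_I(\alpha^2t).\tag{3}$$
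*In particular $k_I=2N(t)$ in (2), and for some $c>0$ we have $\tau_k(\alpha)=\pi k/L+O(k^3/L^4)$ uniformly for $1\le k\le cL$.*

Exceptions in (c) do occur. For example, $\chi_{1/2}$ is a congruence character, so it satisfies Weyl's law.

**Theorem 2.** *Let $\Gamma$ be any cofinite Fuchsian group with $n\ge4$ cusps, and let $S$ be a set of cusps with $1\le|S|\le n-3$. Let $\mathbb T_S$ be the torus of unitary characters that are trivial on elliptic elements and on the stabilizers of the cusps in $S$. For all $\chi\in\mathbb T_S$ outside a meagre set of Haar measure zero, $(\Gamma,\chi)$ has no nonzero Maass cusp form.*

For these $\chi$ the Laplacian has only its finitely many residual eigenvalues, and the Selberg zeta-function has no non-real zero on the critical line. To my knowledge, Theorems 1 and 2 give the first unconditional failures of Weyl's law for a cofinite Fuchsian group with a unitary character. They do not settle the Phillips–Sarnak conjecture for the trivial character.

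### Method

We use the truncated Laplacian of [LP, CdV] and analytic eigenvalue branches as in [PS1, PS2, Wo, HJ]. From [Br, BFM] we take the idea of allowing one Fourier term to grow.

The new step concerns a family of cusp forms approaching a parameter where the frequency of one Fourier term vanishes. We show that this term is zero along the whole family, since otherwise $\alpha^{2s-1}$ would satisfy an impossible algebraic relation. The family therefore continues past that parameter. Repeating the argument along all of $\mathbb R$ kills every Fourier term at one cusp.

## 2. A general criterion

Let $G$ be a discrete group of isometries of $\mathbb H$ with non-compact quotient of finite area. Orientation-reversing elements are allowed. Let $\psi$ be a unitary character, let $\Omega:G\to\mathbb Z$ be a homomorphism, and put $\chi_\alpha=\psi\, e(\alpha\Omega)$ for $\alpha\in\mathbb R$.

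At each cusp $\mathfrak a$ of $G\backslash\mathbb H$, use a coordinate $z=x+iy$ in which the orientation-preserving stabilizer is generated by $\pi_{\mathfrak a}:z\mapsto z+1$. Write $\psi(\pi_{\mathfrak a})=e(\kappa_{\mathfrak a})$ and $m_{\mathfrak a}=\Omega(\pi_{\mathfrak a})$. A *mode* is a pair $\mu=(\mathfrak a,n)$ with $n\in\mathbb Z$. A $\chi_\alpha$-automorphic function has at $\mathfrak a$ the expansion
$$u=\sum_{\mu=(\mathfrak a,n)}u_\mu(y)\,e(\xi_\mu(\alpha)x),\qquad \xi_\mu(\alpha)=n+\kappa_{\mathfrak a}+m_{\mathfrak a}\alpha .$$
We do not reduce $\alpha$ modulo $1$. If $\Delta u=\lambda u$, then
$$-u_\mu''+4\pi^2\xi_\mu(\alpha)^2u_\mu=\lambda y^{-2}u_\mu .\tag{4}$$

If $\xi_\mu\equiv0$ and $\psi$ is nontrivial on the full stabilizer of $\mathfrak a$, then $u_\mu$ always vanishes, and we discard $\mu$. The other modes with $\xi_\mu\equiv0$ are called *open*.

A mode is *moving* if $m_{\mathfrak a}\ne0$. Its *critical parameter* $\alpha_\mu$ is the zero of $\xi_\mu$. The stabilizer of its cusp is $\langle\pi_{\mathfrak a}\rangle$, since $\Omega$ vanishes on a group generated by reflections. We assume:

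**(H)** Moving modes exist, and distinct moving modes have distinct critical parameters.

For a moving mode $\mu=(\mathfrak a,n)$, consider the Eisenstein series
$$E_\mu(z,s)=\sum_{\gamma\in\langle\pi_{\mathfrak a}\rangle\backslash G}\overline{\chi_{\alpha_\mu}(\gamma)}\;y(\gamma z)^s .$$
Its modes are labelled using $\alpha=\alpha_\mu$. It continues meromorphically in $s$, with no non-real poles in $\operatorname{Re}s\ge\frac12$. For $\operatorname{Re}s>\frac12$, it is square-integrable apart from the term $y^s$ at $\mathfrak a$. These standard facts [He] follow by passing to the orientation-preserving subgroup.

Call a finite set $F$ of modes *admissible* if it consists of all the open modes and some, possibly no, moving modes. Put
$$P_F=\mathbb R\smallsetminus\{\alpha_\mu:\mu\text{ moving},\ \mu\notin F\}.$$
The critical parameters form a discrete periodic set, so the components of $P_F$ are bounded intervals.

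Let $M_F(\alpha,\lambda)$ be the space of square-integrable $\chi_\alpha$-automorphic solutions of $\Delta u=\lambda u$ with $u_\rho=0$ for all $\rho\in F$. Put
$$D_F=\{(\alpha,\lambda)\in P_F\times\mathbb R: M_F(\alpha,\lambda)\ne0\}.$$
If $F$ is the set of open modes and $\alpha\in P_F$, then $M_F(\alpha,\lambda)$ is the space of cusp forms.

**Theorem 3.** *Assume (H), and let $F$ be admissible. Suppose that for each moving $\mu\notin F$ there is $\rho\in F$ such that the $\rho$-mode of $E_\mu(\cdot,s)$ does not vanish identically in $s$. Then $D_F$ has no accumulation point in $P_F\times\mathbb R$.*

We prove this in §§3–4.

## 3. Analytic branches

Choose $Y_0$ large, so that the regions $y>Y_0$ are disjoint cusp neighbourhoods. A partition of unity gives a smooth real function $h$ with $h\circ\gamma=h+\Omega(\gamma)$, and $h=m_{\mathfrak a}x$ for $y>Y_0$ at each $\mathfrak a$. The substitution $u=e(\alpha h)f$ identifies $\chi_\alpha$-automorphic functions $u$ with $\psi$-automorphic functions $f$, and $u_\mu=f_\mu$ for $y>Y_0$. The Dirichlet integral becomes
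$$q_\alpha(f)=\int_{G\backslash\mathbb H}|df+2\pi i\alpha f\,dh|^2 .$$

Fix $Y>Y_0$. Above height $Y$, the mode $\mu$ contributes to $q_\alpha(f)$ and $\|f\|^2$ the amounts
$$\int_Y^\infty\bigl(|f_\mu'|^2+4\pi^2\xi_\mu(\alpha)^2|f_\mu|^2\bigr)dy\quad\text{and}\quad\int_Y^\infty|f_\mu|^2\frac{dy}{y^2}.\tag{5}$$
Both are halved at a cusp fixed by a reflection.

Let $H_F$ be the space of $\psi$-automorphic $f\in L^2$ with $f_\rho(y)=0$ for $y>Y$ and $\rho\in F$. For $\mu=(\mathfrak a,n)\notin F$ we have $|\xi_\mu(\alpha)|\asymp1+|n|$, locally uniformly on $P_F$. Hence the form domain
$$V_F=\{f\in H_F:q_\alpha(f)<\infty\}$$
is independent of $\alpha\in P_F$, and $q_\alpha$ is a polynomial in $\alpha$ whose coefficients are bounded forms on $V_F$. Also, for $y_1\ge Y$,
$$\int_{y>y_1}|f|^2\ll y_1^{-2}q_\alpha(f).\tag{6}$$
With Rellich's lemma, this shows that $V_F\subset H_F$ is compact.

The associated operators $A^F_\alpha$ on $H_F$ therefore form a self-adjoint holomorphic family of type (B) with compact resolvent. By [Ka, Ch. VII, Thm. 3.9 and Rem. 4.22], on each component $J$ of $P_F$ there is a real-analytic orthonormal eigenbasis $f_j(\alpha)$, with real-analytic eigenvalues $\lambda_j(\alpha)\ge0$.

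Differentiation gives $\lambda_j'=(\partial_\alpha q_\alpha)(f_j)$. Thus $|\lambda_j'|\ll\lambda_j+1$ on compact subsets of $J$, uniformly in $j$. It follows that a compact subset of $J\times\mathbb R$ meets the graph of $\lambda_j$ for only finitely many $j$.

The space $M_F(\alpha,\lambda)$ corresponds to those $f\in\ker(A_\alpha^F-\lambda)$ whose $F$-modes also vanish on $(Y_0,Y)$. Indeed, every test function is the sum of an element of $V_F$ and of $F$-modes supported in $y>Y_0$. So such an $f$ satisfies the eigenvalue equation against all test functions. The converse holds because $L^2$ eigenfunctions have finite Dirichlet integral. In particular, $M_F(\alpha,\lambda)$ is finite-dimensional.

An *$F$-branch* is a real-analytic function on a whole component $J$ of $P_F$ whose graph lies in $D_F$.

**Lemma 4.** *If a sequence of distinct points of $D_F$ converges in $J\times\mathbb R$, then infinitely many of them lie on the graph of some $\lambda_j$ that is an $F$-branch. In particular, every $F$-branch is one of the $\lambda_j$.*

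*Proof.* By local finiteness, we may assume that all the points lie on the graph of one function $\lambda=\lambda_j$. Let $f_1,\dots,f_r$ be the basis vectors whose eigenvalue is identically $\lambda$. By local finiteness and analyticity, they span the eigenspace at all but finitely many of the points.

The Gram determinant of the $r$ vectors $(f_{i,\rho})_{\rho\in F}\in L^2(Y_0,Y)^F$ is real-analytic in $\alpha$ and vanishes at those points. So it vanishes on $J$. Hence $M_F(\alpha,\lambda(\alpha))\neq0$ on $J$. ∎

**Lemma 5.** *Let $\alpha_\mu$ be the left endpoint of $J$. There are $C,\varepsilon>0$ such that, for every $j$, the function $e^{C\alpha}(\lambda_j(\alpha)+1)$ is non-decreasing on $(\alpha_\mu,\alpha_\mu+\varepsilon)$. Each $\lambda_j$ has finite limits at both endpoints of $J$.*

*Proof.* The compact part $y\le Y$ contributes $O(q_\alpha(f)+\|f\|^2)$ to $(\partial_\alpha q_\alpha)(f)$. By (H), each mode $\rho\notin F\cup\{\mu\}$ satisfies $|\partial_\alpha\xi_\rho^2|\ll\xi_\rho^2$, uniformly near $\alpha_\mu$. For the remaining mode, $\partial_\alpha\xi_\mu^2>0$ when $\alpha>\alpha_\mu$.

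By (5), $\lambda_j'\ge-C(\lambda_j+1)$. This proves the monotonicity and the existence of a finite left limit. For the right endpoint, replace $\Omega$ by $-\Omega$. ∎

## 4. Passing a critical parameter

Fix a moving mode $\mu\notin F$, and put $F'=F\cup\{\mu\}$. By (H), $\alpha_\mu\in P_{F'}$. Let $u^\flat$ denote $u$ with its $\mu$-mode deleted above height $Y$.

For $\alpha\in P_{F'}$ and $\lambda\in\mathbb C$, let $R(\alpha,\lambda)$ be the space of $\chi_\alpha$-automorphic solutions of $\Delta u=\lambda u$ such that $u^\flat\in L^2$ and $u_\rho=0$ for $\rho\in F$. No growth condition is placed on $u_\mu$. The functions $u^\flat$ decay exponentially in all cusps.

For real $\lambda_1,\lambda_2$, and for $u\in R(\alpha,\lambda_1)$ and $v\in R(\alpha,\lambda_2)$, Green's formula gives
$$(\lambda_2-\lambda_1)\langle u^\flat,v^\flat\rangle=u_\mu'(Y)\overline{v_\mu(Y)}-u_\mu(Y)\overline{v_\mu'(Y)}.\tag{7}$$
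Taking $\lambda_1=\lambda_2$, we obtain:

**(∗)** For real $\lambda$, the image of $R(\alpha,\lambda)$ under $u\mapsto u_\mu$ is either zero or spanned by one real solution of (4). The kernel is $M_{F'}(\alpha,\lambda)$.

**Lemma 6.** *Let $(\alpha_0,\lambda_0)\in P_{F'}\times\mathbb R$. Then $d=\dim R(\alpha_0,\lambda_0)$ is finite and $d-1+|F|\geq0$. On a neighbourhood $U\subset\mathbb C^2$ of this point, there are a holomorphic $(d-1+|F|)\times d$ matrix $B$ and holomorphic linear forms $a,b$ on $\mathbb C^d$ with the following property. For $(\alpha,\lambda)\in U$ with $\alpha$ real, there is an isomorphism $v\mapsto u$ from $\ker B(\alpha,\lambda)$ to $R(\alpha,\lambda)$ such that*
$$u_\mu(Y)=a(v),\qquad u'_\mu(Y)=b(v).$$

*Proof.* Take $U$ small. Choose $Y'\in(Y_0,Y)$ so close to $Y$ that, for parameters in $U$ and modes in $F'$, no nonzero solution of (4) vanishes at both $Y'$ and $Y$. Let $\eta(y)$ be smooth, supported in $y>Y_0$, and equal to $1$ for $y\ge Y'$.

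For $(a,b)\in\mathbb C^2$, let $g$ solve (4) for the mode $\mu$ with $g(Y)=a$ and $g'(Y)=b$. Let $\omega$ be the $\psi$-automorphic function supported in the cusp of $\mu$ whose only mode there is $\omega_\mu=-y^2(\eta''g+2\eta'g')$. Writing $V_{F'}^*$ for the antidual, define
$$\mathcal T(\alpha,\lambda):V_{F'}\oplus\mathbb C^2\to V_{F'}^*\oplus\mathbb C^{F'},$$
$$(f,a,b)\mapsto\Bigl(q_\alpha(f,\cdot)-\lambda\langle f,\cdot\rangle+\langle\omega,\cdot\rangle,\ \bigl(f_\rho(Y')\bigr)_{\rho\in F'}\Bigr).$$
This family is holomorphic. By the Lax–Milgram lemma and the compactness of $V_{F'}\subset H_{F'}$, it is Fredholm of index $2-|F'|=1-|F|$.

Let $\alpha$ be real and $(f,a,b)\in\ker\mathcal T$. For $\rho\in F'$, the function $f_\rho$ solves (4) on $(Y',Y)$ and vanishes at both ends. So it vanishes for $y\ge Y'$. As in §3, the first equation then holds against all test functions. Hence
$$u=e(\alpha h)f+\eta(y)g(y)e(\xi_\mu(\alpha) x),$$
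with the last term placed in the cusp of $\mu$, belongs to $R(\alpha,\lambda)$ and has $u_\mu=g$. Conversely, each $u\in R(\alpha,\lambda)$ arises uniquely in this way, by taking $g=u_\mu$.

It remains to apply Lyapunov–Schmidt reduction. Split off the kernel and cokernel of $\mathcal T(\alpha_0,\lambda_0)$. The remaining block is invertible on $U$, after shrinking $U$. Its Schur complement is $B$, and $(f,a,b)$ is a linear function of $v$ that depends holomorphically on $(\alpha,\lambda)$. ∎

**Proposition 7.** *Let $\lambda$ be an $F$-branch on $J$, and let $\alpha_\mu$ be an endpoint of $J$. Suppose that some $F$-mode of $E_\mu(\cdot,s)$ does not vanish identically in $s$. Then $\lambda$ extends to an $F'$-branch on the component of $P_{F'}$ containing $J$.*

*Proof.* After translating $\alpha$ and possibly changing its sign, we may assume that $\alpha_\mu=0$ is the left endpoint. Then $|\xi_\mu(\alpha)|=m\alpha$ on $J$, with $m>0$. By Lemma 5, $\lambda(\alpha)$ has a finite limit $\lambda_0$ as $\alpha\downarrow0$. Apply Lemma 6 at $(0,\lambda_0)$.

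Let $\mathcal K$ be the field of convergent Puiseux series, that is, germs at $0^+$ of meromorphic functions of some root $\alpha^{1/n}$. It is closed under differentiation and square roots, and it does not contain $\log\alpha$.

*Step 1: $\lambda\in\mathcal K$.* Let $s$ be non-real with $\operatorname{Re}s>\frac12$, and let $u\in R(0,s(1-s))$. Write $u_\mu=c_1y^s+c_2y^{1-s}$. Then $u-c_1E_\mu(\cdot,s)$ is a square-integrable eigenfunction with non-real eigenvalue, so it is zero.

If $u\neq0$, all $F$-modes of $E_\mu(\cdot,s)$ therefore vanish. By hypothesis this happens only for a discrete set of $s$. So $R(0,\cdot)$ is zero at points arbitrarily close to $\lambda_0$, and some $d\times d$ minor $p$ of $B$ satisfies $p(0,\cdot)\not\equiv0$.

On the other hand, $0\ne M_F(\alpha,\lambda(\alpha))\subset R(\alpha,\lambda(\alpha))$. So all $d\times d$ minors vanish along the branch, and in particular $p(\alpha,\lambda(\alpha))=0$. By Weierstrass preparation and Puiseux's theorem, the roots of $p$ near $(0,\lambda_0)$ are given by finitely many elements of $\mathcal K$. Distinct ones take distinct values for small $\alpha>0$. By continuity, $\lambda$ is one of them.

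*Step 2: a linear relation over $\mathcal K$.* Suppose the conclusion fails. By Lemma 4 applied to $F'$, we have $M_{F'}(\alpha,\lambda(\alpha))=0$ for $\alpha$ outside a discrete subset of $J$. For these $\alpha$, (∗) shows that $R(\alpha,\lambda(\alpha))$ is one-dimensional, and hence equals $M_F(\alpha,\lambda(\alpha))$. The $\mu$-mode of a nonzero element is then a nonzero multiple of the decaying solution
$$W(y)=\sqrt y\,K_\nu(2\pi m\alpha y),\qquad \nu=\sqrt{\tfrac14-\lambda(\alpha)}\in\mathcal K .$$
Since $\chi_\alpha$ is nontrivial for small $\alpha>0$, we have $\lambda(\alpha)>0$. Hence $|\operatorname{Re}\nu|<\frac12$.

The matrix $B(\alpha,\lambda(\alpha))$ has entries in $\mathcal K$ and rank less than $d$. Choose a nonzero kernel vector in $\mathcal K^d$. Lemma 6 gives $a,b\in\mathcal K$, not both zero, such that
$$\ell(W)=0,\qquad\text{where }\ \ell(g)=a\,g'(Y)-b\,g(Y).\tag{8}$$
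By continuity this holds for all small $\alpha>0$. If $\lambda$ is constant, the same construction gives $a,b$ meromorphic in $\alpha$.

*Step 3: the relation is impossible.* The solutions
$$g_\nu(y)=y^{1/2+\nu}\,{}_0F_1\bigl(;1+\nu;(\pi m\alpha y)^2\bigr)$$
of (4) are holomorphic in $(\alpha,\nu)$ for $\operatorname{Re}\nu>-1$. For $\nu\notin\mathbb Z$, the solutions $g_{\pm\nu}$ are independent, and
$$2W=\Gamma(\nu)(\pi m\alpha)^{-\nu}g_{-\nu}+\Gamma(-\nu)(\pi m\alpha)^{\nu}g_\nu .\tag{9}$$

Suppose first that $\nu\not\equiv0$. Then (8) reads
$$\ell(g_{-\nu})=\frac{\Gamma(1-\nu)}{\Gamma(1+\nu)}(\pi m)^{2\nu}\,\alpha^{2\nu}\,\ell(g_\nu).\tag{10}$$
The elements $\ell(g_{\pm\nu})$ of $\mathcal K$ are not both zero, so neither is zero. Thus $\alpha^{2\nu(\alpha)}\in\mathcal K$. Its logarithmic derivative $2\nu'\log\alpha+2\nu/\alpha$ also lies in $\mathcal K$. This forces $\nu'=0$, so $\lambda$ is constant.

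Now take $a,b$ meromorphic. Then (10) makes $\alpha^{2\nu}$ meromorphic at $0$, so $2\nu\in\mathbb Z$. This contradicts $\nu\ne0$ and $|\operatorname{Re}\nu|<\frac12$.

Suppose finally that $\nu\equiv0$. The series for $K_0$ gives $W=\tilde g-(\log\alpha)g_0$, where $\tilde g$ and $g_0$ are independent solutions that are holomorphic in $\alpha$. Then (8) gives $\log\alpha\in\mathcal K$, again a contradiction. ∎

*Proof of Theorem 3.* If $D_F$ has an accumulation point, Lemma 4 gives an $F$-branch $\lambda$ on some interval $J$.

The hypothesis of the theorem passes to every admissible set containing $F$. So we may apply Proposition 7 repeatedly, alternating between left and right endpoints. We obtain sets $F\subset F_1\subset F_2\subset\cdots$ such that $\lambda$ extends to an $F_i$-branch for each $i$. The domains exhaust $\mathbb R$, so $\bigcup_i F_i$ contains every moving mode.

Fix $\alpha\in J$. The spaces $M_{F_i}(\alpha,\lambda(\alpha))$ are nonzero, finite-dimensional and decreasing, so they share an element $u\ne0$. All Fourier terms of $u$ vanish at a cusp with $m_{\mathfrak a}\neq0$. Since $u$ is real-analytic, $u=0$. This is a contradiction. ∎

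## 5. Proof of Theorem 2

Choose $\mathfrak a\in S$ and distinct cusps $\mathfrak b,\mathfrak c,\mathfrak d\notin S$. Use the standard presentation of $\Gamma$. The values of a character on the handle generators, and on $\pi_{\mathfrak e}$ for $\mathfrak e\notin S\cup\{\mathfrak d\}$, are free coordinates on $\mathbb T_S$.

Define $\Omega$ by $\Omega(\pi_{\mathfrak b})=1$, $\Omega(\pi_{\mathfrak c})=-1$, and $\Omega=0$ on the other standard generators. For $\psi\in\mathbb T_S$, condition (H) holds whenever $\psi(\pi_{\mathfrak b})\psi(\pi_{\mathfrak c})\ne1$, hence for almost every $\psi$.

For all modes $\mu$ at $\mathfrak b$, the character $\chi_{\alpha_\mu}$ equals $\chi=\psi\,e(-\kappa_{\mathfrak b}\Omega)$. The map $\psi\mapsto\chi$ is a surjective homomorphism onto the torus $\mathbb T_{S\cup\{\mathfrak b\}}$. For $\operatorname{Re}s>1$, the constant term of $E_\mu$ at $\mathfrak a$ has the usual double-coset expansion
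$$\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\,y^{1-s}\sum_c c^{-2s}\,\Sigma_c(\chi).$$
Here $c$ runs through an increasing sequence of positive numbers, and $\Sigma_c(\chi)$ is a finite nonempty sum of values $\overline{\chi(\gamma)}$.

Each $\Sigma_c$ is a trigonometric polynomial on $\mathbb T_{S\cup\{\mathfrak b\}}$ that is positive at $\chi=1$. So it is nonzero almost everywhere. Hence, for almost every $\psi$, this constant term does not vanish identically in $s$. The same holds for the modes at $\mathfrak c$.

Apply Theorem 3 with $F$ the set of open modes. For almost every $\psi$, only countably many of the characters $\psi\,e(\alpha\Omega)$ have a nonzero cusp form.

Let $\mathbb T^\circ_S$ consist of the characters in $\mathbb T_S$ that are nontrivial at every cusp outside $S$. It is open and has full measure. Let $\mathcal E_\Lambda\subset\mathbb T_S^\circ$ be the set of characters having a nonzero cusp form with eigenvalue at most $\Lambda$.

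This set is relatively closed. Indeed, along a sequence of characters converging in $\mathbb T_S^\circ$, normalized cusp forms with eigenvalue at most $\Lambda$ have a locally uniformly convergent subsequence, by elliptic regularity. Their nonzero frequencies stay bounded away from $0$, so (6) holds uniformly. The limit is therefore a nonzero cusp form.

Fubini's theorem and translation invariance now give
$$\operatorname{meas}(\mathcal E_\Lambda)=\int_{\mathbb T_S}\int_0^1\mathbf 1_{\mathcal E_\Lambda}\bigl(\psi\,e(\alpha\Omega)\bigr)\,d\alpha\,d\psi=0 .$$
Being relatively closed and null, $\mathcal E_\Lambda$ is nowhere dense. Taking the union over $\Lambda\in\mathbb N$ proves the theorem. ∎

## 6. Proof of Theorem 1

A calculation gives $\iota\pi_\infty\iota=\pi_\infty\pi_0$. Thus $G=\langle\pi_\infty,\iota\rangle\cong\mathbb Z*\mathbb Z/2$ contains $\Gamma_0(4)$ with index two. It has the fundamental domain
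$$\{0<x<1,\ |z-\tfrac12|>\tfrac12\},$$
of area $\pi$. Put $\Omega(\pi_\infty)=1$, $\Omega(\iota)=0$, $\psi(\pi_\infty)=1$ and $\psi(\iota)=\pm1$. The two signs give the even and the odd forms.

The cusps of $G$ are $\infty$ and $0$. The moving modes are $(\infty,n)$, with critical parameter $-n$, so (H) holds. The cusp $0$ is fixed by $\iota$. Its constant mode is open in the even case and discarded in the odd case. Every $E_\mu$ equals
$$E^\pm(z,s)=y^s+\sum_{c>0,\ 2\mid c}(\pm1)^{c/2}\sum_{(d,c)=1}\frac{y^s}{|cz+d|^{2s}} .$$

### Proof of (b)

For $s>1$ the series $E^+$ is positive, so its constant term at the cusp $0$ is nonzero. Theorem 3 with $F=\{(0,0)\}$ gives (b).

### Proof of (a)

For $r\neq 0$, the coefficient of $e(rx)$ in $E^-$ is a Bessel factor, not identically zero, times
$$\sum_{c>0,\ 2\mid c}(-1)^{c/2}c^{-2s}\sum_{d\bmod c,\ (d,c)=1}e(rd/c).$$
The first term is $-(-1)^r2^{-2s}$, so this Dirichlet series is not identically zero.

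From now on let $\mu=(\infty,0)$. Theorem 3 applies to $\{\mu\}$, and shows that $D=D_{\{\mu\}}$ has no accumulation point in $(-1,1)\times\mathbb R$. The points of $D$ with $\alpha=0$ are the unperturbed odd cuspidal eigenvalues.

Hence for each $\Lambda$ there is $\varepsilon>0$ such that $D$ misses $(0,\varepsilon]\times[0,\Lambda]$. All odd eigenvalues in this box are simple. Indeed, the $\mu$-mode of an eigenfunction is a multiple of $W$, so a multiple eigenvalue would give a point of $D$.

Odd functions vanish on $|z-\frac12|=\frac12$. Hardy's strict inequality on the vertical half-lines of the fundamental domain shows that every odd eigenvalue exceeds $\frac14$, for every real $\alpha$.

For $\alpha\in(0,1)$, the Laplacian on odd functions is $A_\alpha^\emptyset$, and its eigenfunctions are cusp forms. Given $k$ and $\delta>0$, sharpness of Hardy's constant gives a $k$-dimensional space of functions $w\in C_c^\infty(Y,\infty)$ with
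$$\int|w'|^2\,dy\le(\tfrac14+\delta)\int|w|^2y^{-2}\,dy.$$
Apply the min–max principle to the functions $w(y)e(\alpha x)$. It shows that the $k$-th smallest odd eigenvalue tends to $\frac14$ as $\alpha\downarrow0$. For small $\alpha$ this eigenvalue is therefore simple, and coincides with exactly one of the analytic functions $\lambda_j$ of §3.

Conversely, each $\lambda_j$ is bounded near $0$ by Lemma 5. So it is simple for small $\alpha$, and by continuity it is the $k$-th smallest eigenvalue there, for a fixed $k$.

We can therefore list the $\lambda_j$ as $\frac14+\tau_k^2$, $k\ge1$. The $\tau_k$ are distinct, positive and real-analytic on $(0,1)$, and tend to $0$ as $\alpha\downarrow0$. By complex conjugation and Lemma 4, $\tau_k(1-\alpha)$ is again one of these functions. This gives the limit at $1$.

By (b) and Lemma 4, each curve of [BFM] is one of our $\tau_k$. The asymptotic formula in (d) shows that the numberings agree.

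### Proof of (c)

By (b), even cusp forms exist for only countably many $\alpha$. Two distinct analytic functions $\tau_k$ agree at only countably many points. This gives the description of the zeros and their simplicity.

To count them, apply Dirichlet–Neumann bracketing to $A_\alpha^\emptyset$, cutting the cusps at the heights $2^jy_1$, $j\ge0$. By the classical Weyl law, the compact part has
$$\bigl(\pi+O(1/y_1)+o(1)\bigr)\frac{T^2}{4\pi}$$
eigenvalues below $T^2$.

Consider a piece $H<y<2H$. By (5), a mode contributes no such eigenvalue unless $2\pi|\xi|H\le T$, and then it contributes $O(T)$. There are $O_\alpha(T/H)$ such modes, since $|\xi|\gg_\alpha1+|n|$. So the cusps contribute $O_\alpha(T^2/y_1)$ in total. Letting $T\to\infty$ and then $y_1\to\infty$ gives the asymptotic $T^2/4$.

### Proof of (d)

*A phase function.* Apply §4 with $F=\emptyset$, $m=1$ and $\lambda=\frac14+t^2$. At a point outside $D$, (∗) and Lemma 6 give $d=1$, and $B$ has no rows. So $R(\alpha,\lambda)$ is a line. Its $\mu$-mode is spanned by a real solution $g\ne0$, which can locally be chosen real-analytic in $(\alpha,\lambda)$. By complex conjugation, the line spanned by $g$ is even in $\alpha$.

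Let $w=g\,g_{it}'-g'g_{it}$ be the Wronskian. For real $t\ne0$ we have $w\ne0$, because $g_{it}$ and $\overline{g_{it}}=g_{-it}$ are independent. Moreover,
$$g\ \propto\ g_{it}+\sigma\, g_{-it},\qquad \sigma=-w/\bar w .$$
For $\alpha=0$ and $t\neq0$, the line $R$ is spanned by $E^-(\cdot,\frac12+it)$. Put $\zeta^*(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$. By the scattering matrix of $\Gamma_0(4)$ [BFM, §§2.1–2.2], the constant term of $E^-$ at $\infty$ is
$$y^s+\frac{\zeta^*(2s-1)}{\zeta^*(2s)}\,\frac{2^{2-2s}-1}{2^{2s}-1}\,y^{1-s}.$$
The functional equation of $\zeta^*$ then gives $\sigma(0,t)=\frac{\Gamma(it)}{\Gamma(-it)}e^{-i\varphi(t)}$. This tends to $-1$ as $t\to0$.

It follows that $w(0,0)\neq0$. Otherwise $g=c\sqrt y$ at $(0,0)$ with $c\ne0$ real. Then $w(0,t)=ict+O(t^2)$, and $\sigma(0,t)$ would tend to $+1$.

Fix $T>\max I$ and a small $\varepsilon>0$. The rectangle $[0,\varepsilon]\times[0,T+1]$, minus the points $(0,t)$ at which $N$ jumps, is simply connected. On it we define a real-analytic function $\Phi$ by
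$$\sigma=\frac{\Gamma(it)}{\Gamma(-it)}e^{-i\Phi},\qquad\Phi(\alpha,0)=0 .$$
Since $\sigma$ is even in $\alpha$, we have
$$\Phi(\alpha,t)=\Phi(0,t)+O(\alpha^2t)\qquad(t\in I).\tag{11}$$

For $\alpha,t>0$, the number $\frac14+t^2$ is an odd eigenvalue exactly when $g\propto W$. By (9), this means
$$\Psi(\alpha,t):=2t\log\frac1{\pi\alpha}+\Phi(\alpha,t)\in2\pi\mathbb Z .$$

*The numbering.* Near $(0,0)$, the function $\Psi(\alpha,\cdot)$ increases strictly from $0$. Since $\tau_k$ gives the $k$-th eigenvalue for small $\alpha$, we get
$$\Psi(\alpha,\tau_k(\alpha))=2\pi k\tag{12}$$
for $\alpha$ small in terms of $k$.

By Lemma 5, we may choose $\varepsilon$ so that $\alpha\le\varepsilon$ and $\tau_k(\alpha)\le T$ imply $\tau_k\le T+1$ on $(0,\alpha]$. By continuity along the curve, (12) holds whenever $\alpha\le\varepsilon$ and $\tau_k(\alpha)\le T$.

*The jumps.* The function $\Phi(0,t)-\varphi(t)$ is locally constant, takes values in $2\pi\mathbb Z$, and vanishes near $0$. Suppose that $N$ jumps by $r$ at $t_0$. We show that $\Phi(0,\cdot)$ jumps there by $2\pi r$.

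The function $\Phi$ does not depend on $Y$. Choose $Y$ so that the constant term of $E^-(\cdot,\frac12+it_0)$ is nonzero at $Y$. The eigenfunctions of $A^{\{\mu\}}_\alpha$ are the truncations $u^\flat$ of those $u\in R$ with $u_\mu(Y)=0$; to see this, continue the $\mu$-mode past $Y$ as a solution of (4). By (∗) and the choice of $Y$, at $(0,t_0)$ these eigenfunctions are exactly the cusp forms. So $\frac14+t_0^2$ has multiplicity $r$ for $A_0^{\{\mu\}}$.

Take $\delta>0$ small, and then $\alpha>0$ small. The operator $A_\alpha^{\{\mu\}}$ has $r$ eigenvalues with $|t-t_0|<\delta$. They are simple because $\dim R=1$. Hence $g(Y)$ vanishes at exactly $r$ values of $t$ in this interval.

Let $\theta$ be a continuous polar angle of the line through $(g'(Y),g(Y))$. By (7), $\theta$ increases strictly with $t$. At $t_0\pm\delta$ it is close, modulo $\pi$, to the nonzero angle belonging to $E^-(\cdot,\frac12+it_0)$. So $\theta$ increases across the interval by $r\pi+o(1)$, where first $\alpha\to0$ and then $\delta\to0$.

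Finally,
$$g\propto\operatorname{Im}\bigl(e^{i\Phi/2}\,\Gamma(1-it)\,g_{it}\bigr),$$
and the Cauchy data of $g_{it}$ at $Y$ converge to those of $y^{1/2+it_0}$. In the limit, the map $\Phi/2\mapsto\theta$ is thus an orientation-preserving homeomorphism of $\mathbb R/\pi\mathbb Z$. So $\Phi$ increases by $2\pi r+o(1)$, as required.

We have shown that $\Phi(0,t)=\varphi(t)+2\pi N(t)$. With (11) and (12), this proves (3). Comparing (3) with (2) gives $k_I=2N(t)$.

*The uniform asymptotic formula.* Take $I=[0,t_1]$ with $t_1$ small. If $k\le cL$ with $c$ small, then $\Psi(\alpha,t)=2\pi k$ has a solution $t\in I$. By (a) and (12), this solution is $\tau_k(\alpha)$.

The function $\varphi$ is odd, and $\zeta'(0)/\zeta(0)=\log2\pi$ gives $\varphi(t)=2t\log(4/\pi)+O(t^3)$. So (3) becomes
$$2tL=2\pi k+O(t^3+\alpha^2t).$$
This gives first $t\asymp k/L$, and then $t=\pi k/L+O(k^3/L^4)$. ∎
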